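# Longest Path has a polynomial Turing kernel

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that deciding whether an undirected graph has a path on $k$ vertices takes deterministic polynomial time, given an oracle for instances of size $k^{O(1)}$. This settles a central open problem on Turing kernelization. The same holds for long cycles and long $s$–$t$ paths. In contrast, we prove that the directed problem is WK[1]-hard.

## 1. Introduction

A *polynomial Turing kernel* for a parameterized problem is a polynomial-time algorithm that solves it with an oracle for instances of the same problem of size $k^{O(1)}$, where $k$ is the parameter. The problem *$k$-Path* asks whether a graph has a simple path on $k$ vertices.

**Previous work.** Unless NP ⊆ coNP/poly, $k$-Path has no ordinary polynomial kernel [1, 5]. Witteveen, Bottesch and Torenvliet [10] extended this lower-bound method to their *psize* kernels, which make $k^{O(1)}$ nonadaptive queries. They also separated several kinds of Turing kernel using artificial problems. They name the existence of a polynomial Turing kernel for $k$-Path as a major open question, and Jansen, Pilipczuk and Wrochna [9] call it arguably the main open problem of the area.

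Positive answers were known only for restricted graph classes.

- Jansen [7] treated planar, bounded-degree, claw-free and $K_{3,t}$-minor-free graphs.
- Jansen, Pilipczuk and Wrochna [9] treated graphs excluding a fixed topological minor, also in the presence of a given modulator of size $k^{O(1)}$.

On the negative side, Hermelin, Kratsch, Sołtys, Wahlström and Wu [6] introduced the class WK[1] and conjectured that WK[1]-hard problems have no polynomial Turing kernels. They proved that the *multicoloured* path problem is WK[1]-complete and left the uncoloured problem open. Jansen and Marx [8] adopted the nonexistence of a polynomial Turing kernel for $k$-Path as a working hypothesis.

**Results.** We refute that hypothesis unconditionally.

**Theorem 1.** *On general undirected graphs, the following problems have deterministic polynomial Turing kernels with parameter $k$: $k$-Path; deciding whether there is a cycle of length at least $k$; and deciding whether there is an $s$–$t$ path of length at least $k$.*

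**Theorem 2.** *Directed $k$-Path is WK[1]-hard. It therefore has no polynomial Turing kernel unless every problem in WK[1] has one in the sense of [6].*

The kernel in Theorem 1 is adaptive. Its exponent is large and we do not optimize it.

**Idea of the proof.** As in [7, 9], we repeatedly find a vertex set $H$ of polynomial size with a small boundary and delete an irrelevant vertex from it. The new step is to show that such a vertex always exists and can be found. We show that each vertex of $H$ on a suitable longest path has a description of $\frac12\log|H|+O(\log k)$ bits that can be decoded without knowing the path. If $|H|$ is a large polynomial in $k$, some vertex has no description and can be deleted.

A description follows a branch in a hierarchy of nested regions. The product of the widths of the steps on each branch is $k^{O(1)}$ (Sections 3 and 4). Exchange arguments and sampling let us skip along the branch cheaply (Section 5).

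## 2. Reduction to a marking theorem

Graphs are simple, and undirected until Section 6. Logarithms are binary. We write $p(K)$ for the largest number of vertices on a path of $K$. We write $\operatorname{circ}(K)$ for the length of a longest cycle, with $\operatorname{circ}(K)=2$ for forests. An *$A$-path* has two distinct ends in $A$ and no inner vertex in $A$. We use four known facts.

- **(F1)** If $C$ is a cycle in a 2-connected graph, any two distinct vertices are joined by a path containing at least half the edges of $C$. (Take two disjoint paths to $C$ and the longer arc.)
- **(F2)** A 3-connected graph $T$ with a path of length $\ell$ has a cycle of length at least $2\ell/5$ (Bondy and Locke [2]). In particular $p(T)\le 3\operatorname{circ}(T)$.
- **(F3)** Given a vertex set $A$, an edge set $F$ and $q\ge1$, either there are $q$ disjoint $A$-paths that each use an edge of $F$, or at most $2q-2$ vertices meet all such paths. This is the theorem on non-zero $A$-paths of Chudnovsky et al. [3], with the edges of $F$ labelled by the standard basis of $\mathbb Z_2^F$ and all other edges by $0$.
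- **(F4)** A 2-connected graph with a path of length $\ell$ has a cycle of length at least $\sqrt\ell$ (Dirac [4]).

**Theorem 3 (marking).** *There is an integer constant $\kappa$ with the following property. Let $k\ge2$, let $s\neq t$ be vertices of $G$, and let $H\subseteq V(G)\setminus\{s,t\}$ satisfy $|N(H)|\le k+1$ and $p(G[H])<k$. From $k$, $H$ and $G[H\cup N(H)]$, in time $(k+|H|)^{O(1)}$ with an NP oracle, one can compute a set $M\subseteq H$ such that*

- *$|M|\le k^\kappa\sqrt{|H|}$, and*
- *if $G$ has an $s$–$t$ path, then some longest $s$–$t$ path meets $H$ only in $M$.*

**Proof of Theorem 1 from Theorem 3.** We give a procedure that either finds a $k$-vertex path in $G-\{s,t\}$ or computes the length of a longest $s$–$t$ path, if there is one.

Put $n_0=k^{2\kappa}+1$. If $G-\{s,t\}$ has fewer than $n_0$ vertices, use the oracle directly. Otherwise compute a depth-first search forest of $G-\{s,t\}$. If some branch has $k$ vertices, stop.

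Add an artificial root and take a lowest node with at least $n_0$ proper descendants. Each of its child subtrees has at most $n_0$ vertices, so some union $H$ of them has $n_0\le|H|<2n_0$. Every neighbour of $H$ is an ancestor or a terminal, so $|N(H)|\le k+1$. If the oracle finds a $k$-vertex path in $G[H]$, stop. Otherwise Theorem 3 gives $M\subsetneq H$. Delete $H\setminus M$ and repeat.

All queries are NP queries of size $k^{O(1)}$. Each problem in Theorem 1 is NP-complete, so the queries can be translated into instances of that problem of size $k^{O(1)}$.

For $k$-Path, add vertices $s,t$ adjacent to all original vertices and run the procedure.

For an $s$–$t$ path of length at least $k\ge2$, restrict to the block of $G+st$ containing the edge $st$, and run the procedure with parameter $4k^2+1$. If it finds a path on that many vertices, the answer is yes by (F4) and (F1). Otherwise it returns the optimum.

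For a cycle of length at least $k\ge3$, test each edge $st$ for an $s$–$t$ path of length at least $k-1$. ∎

## 3. Structural lemmas

### 3.1 Splitting along separators of size at most two

We need a rooted form of Tutte's decomposition.

**Lemma 4.** *For every graph $K$ one can compute in polynomial time a rooted forest, the* split forest, *whose nodes $\tau$ carry sets $\emptyset\ne U_\tau\subseteq V_\tau\subseteq V(K)$ with the following properties.*

1. *The sets $V_\tau$ of the roots are the components of $K$. The sets $V_{\tau'}$ of the children $\tau'$ of $\tau$ are the components of $K[V_\tau\setminus U_\tau]$.*
2. *The set $A_\tau:=N_K(V_\tau)$ has at most two vertices.*
3. *Let $T_\tau$ arise from $K[U_\tau\cup A_\tau]$ by making $A_\tau$, and $A_{\tau'}$ for each child $\tau'$, into cliques. Then $T_\tau$ is a topological minor of $K$. Either $T_\tau$ is 3-connected, or $|U_\tau|=1$ and $T_\tau$ is complete.*

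*Proof.* We work top-down and drop the subscript $\tau$. We maintain that if $|A|=2$, then its vertices are joined by a path avoiding $V$.

If $|A|\le1$, let $U$ be one vertex of $V$, adjacent to $A$ if $A\neq\emptyset$. All requirements hold.

Let $|A|=2$. Call a nonempty $U\subseteq V$ *valid* if every component of $K[V\setminus U]$ has at most two neighbours. As $K[V]$ is connected, each such component has a neighbour in $U$. Hence, in the corresponding graph $T$, each vertex of $A$ has a neighbour in $U$.

Start with $U=V$. Suppose $T$ has at least four vertices and is not 3-connected. Take a proper separation $(B_1,B_2)$ of $T$ of order at most two, with the clique $A$ inside $B_1$. Then $B_1\ne A$, since each vertex of $A$ has a neighbour in $U$. The smaller set $B_1\setminus A$ is valid, because each new component has all its neighbours in $B_1\cap B_2$. Repeat until $T$ is 3-connected or a triangle.

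The added edges of $T$ are realized by paths through distinct children and by the path avoiding $V$. So $T$ is a topological minor of $K$. If $|A_{\tau'}|=2$ for a child $\tau'$, the edge on $A_{\tau'}$ lies on a cycle of $T$. This gives the required path avoiding $V_{\tau'}$. ∎

Incomparable nodes have disjoint, nonadjacent sets $V_\tau$. Put $c_\tau=\operatorname{circ}(T_\tau[U_\tau])$. The *grade* of $\tau$ is the least integer $g\ge0$ with $p(K)\le2^gc_\tau$.

**Lemma 5.**

(a) *Let $Q$ be a path in $K$. Among pairwise incomparable nodes of grade $g$, at most $2^{g+1}$ have a set $V_\tau$ that meets $Q$ but contains no end of $Q$.*

(b) *A branch of the split forest contains at most $2^{2g+3}$ nodes of grade $g$.*

*Proof.* Write $p=p(K)$.

(a) The path $Q$ crosses each such $V_\tau$ exactly once, between the two vertices of $A_\tau$. We can reroute the crossing to use at least $c_\tau/2$ vertices of $V_\tau$. This is trivial if $c_\tau=2$. Otherwise apply (F1) in $T_\tau$ to a longest cycle of $T_\tau[U_\tau]$, and realize added edges through the children. After all reroutings, one path has at least $p/2^{g+1}$ vertices in each of these sets.

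(b) Let $\tau_1,\dots,\tau_m$ be consecutive non-root nodes on a branch, and write $i$ for the subscript $\tau_i$. Starting from any $x_1\in A_1$, we build a path through vertices $x_i\in A_i$.

Given $x_i$ with $i<m$, choose $y\in A_{i+1}\cap U_i$. The graph $T_i-(A_i\setminus\{x_i\})$ is an edge or is 2-connected. By (F1) it has an $x_i$–$y$ path with at least $c_i/2$ edges. If the last edge joins the two vertices of $A_{i+1}$, drop it. Let $x_{i+1}$ be the last remaining vertex. This piece can be realized in $K$ inside $\{x_i\}\cup(V_i\setminus V_{i+1})$.

The pieces concatenate to a path inside $\{x_1\}\cup V_1$, and piece $i$ has at least $c_i/2-1$ edges.

Suppose $p>2^{g+1}$. Then nodes of grade $g$ have $c_\tau\ge3$ and are not roots. Each of them, except possibly the last, contributes at least $c_\tau/6\ge p/(6\cdot2^g)$ edges. So there are at most $6\cdot2^g+1$ of them.

Suppose $p\le2^{g+1}$. We bound the length of the whole branch. The $x_i$ take at most $p$ values, each on an interval of indices. Let $x_i=x$ for $i_0\le i\le i_1$. For $i_0<i\le i_1$ we have $A_i=\{x,y_i\}$ with distinct $y_i\in U_{i-1}$. Restarting the construction at $y_{i_0+1}$ gives a path that avoids $x$ and hence visits all these $y_i$. Thus $i_1-i_0\le p$. The branch therefore has at most $p(p+1)+1\le2^{2g+3}$ nodes. ∎

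### 3.2 Separating long cycles from a longest cycle

Let $T$ be 3-connected and let $C$ be a longest cycle of $T$, of length $c$. Choose a root in each component of $T-V(C)$. For each block $B$ of $T-V(C)$, let $r(B)$ be its vertex nearest to the root. The graphs $B-r(B)$ are pairwise disjoint. Call their 2-connected blocks *cells*.

**Lemma 6.**

(a) *Every cycle disjoint from $C$ has length at most $c/2$.*

(b) *For each integer $g\ge1$ there is a set $Z_g$ of at most $2^{4g+11}$ vertices meeting every $V(C)$-path that uses an edge of a cell of circumference greater than $c/2^g$. When $2^g\ge c$ we may, and do, take $Z_g=V(C)$.*

*Proof.* (a) Let $C'$ be such a cycle and take three disjoint $C$–$C'$ paths. Each pair of them forms a cycle with the arcs of $C$ and $C'$ that contain the ends of the third. These three cycles have total length at least $2c+2|C'|$ and at most $3c$.

(b) Let $Q_1,\dots,Q_m$ be disjoint paths of this kind. Say $Q_i$ uses an edge of a cell $F_i\subseteq B_i-r(B_i)$ with $\operatorname{circ}(F_i)>c/2^g$. By (F3) it suffices to prove $m\le2^{4g+10}$. Suppose not.

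If $B_i$ meets $d\ge2$ of the paths, there are $d$ disjoint $C$–$B_i$ paths. Two of their ends are joined by an arc of $C$ of length at most $c/d$. By (F1) that arc can be replaced by a detour through $B_i$ of length more than $c/2^{g+1}$. As $C$ is longest, $d<2^{g+1}$.

By Turán's theorem we can therefore keep at least $m/2^{g+2}$ indices so that $B_i$ misses $Q_{i'}$ for all distinct kept $i,i'$. The kept blocks are distinct, so the kept cells are disjoint. Using (F1), reroute each kept $Q_i$ between its first and last vertices in $F_i$. With $q=6\cdot2^g$, this gives more than $q^3$ disjoint $V(C)$-paths, each of length more than $c/2^{g+1}$.

Delete one edge of $C$, and view the ends of each of these paths as an interval. There are two cases.

- Some $q$ intervals are pairwise disjoint. Then one path of $T$ traverses their $V(C)$-paths in series.
- More than $q^2$ intervals share a point. Order them by left end. By the Erdős–Szekeres theorem, $q$ of them have monotone right ends. Their paths are the rungs of a subdivided ladder, and a zigzag path traverses them all.

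Either way $T$ has a path of length more than $3c$, contradicting (F2). ∎

## 4. A hierarchy of regions

Fix $G,H,k$ as in Theorem 3.

A *state* is a pair $(R,U)$ with $U\subseteq R\subseteq H$ such that every component of $G[R\setminus U]$ has at most two neighbours in $U$. We call $R$ its *region* and these components its *appendages*. Its *torso* $K$ is obtained from $G[U]$ by joining any two neighbours of a common appendage. There are two operations on states.

**Deletion.** For $Z\subseteq U$, the single child is $(R\setminus Z,U\setminus Z)$. It has the same appendages and has torso $K-Z$.

**Splitting.** There is one child $(R_\tau,U_\tau)$ for *every* node $\tau$ of the split forest of $K$. Here $R_\tau$ consists of $V_\tau$ and all appendages with a neighbour in $V_\tau$. Since the neighbours of an appendage form a clique in $K$, the following hold.

- $G[R_\tau]$ is connected and $N(R_\tau)\cap R=A_\tau$.
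- Incomparable nodes have disjoint regions.
- The appendages of $(R_\tau,U_\tau)$ are the sets $R_{\tau'}$ for the forest children $\tau'$ of $\tau$, together with some appendages of $(R,U)$.
- The torso of $(R_\tau,U_\tau)$ is $T_\tau[U_\tau]$.

Each step gets a *label* and a *width* $w$.

- A deletion has label $|Z|$ and width $|Z|+2$.
- The splitting step to $\tau$ has label $(g,h)$ and width $2^{g+3}$. Here $g$ is the grade of $\tau$, and $h$ counts the nodes of grade $g$ on the forest path from the root to $\tau$.

By Lemma 5(b), a label can be written in $O(\log w)$ bits.

**Proposition 7.** *In polynomial time with an NP oracle one can build a tree of states, rooted at $(H,H)$ at level $0$, in which states at even levels undergo deletion and states at odd levels undergo splitting. It has the following properties.*

1. *Distinct states reached by the same label sequence have disjoint regions.*
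2. *For a state with region $R$ and a label of width $w$, any path in $G[R]$ meets the regions of the children with that label in at most $w$ maximal subpaths in total.*
3. *A child's region has at most $w$ neighbours in its parent's region. After a splitting step it has at most two, and it is connected.*
4. *Along every branch, $\sum\log w=O(\log k)$.*

*Proof.* Properties 1–3 hold for any choice of deletion sets. Nodes with equal labels are incomparable, which gives property 1. Property 3 is immediate, as is property 2 for deletions.

Consider property 2 for a splitting label $(g,h)$ and a path $Q$. At most two of the regions contain an end of $Q$, and each of those meets $Q$ in at most three subpaths. Any other region $R_\tau$ that meets $Q$ is crossed once, between the two vertices of $A_\tau$. The crossing meets $V_\tau$, since otherwise an appendage would have three neighbours. The vertices of $Q$ in $U$ form a path of $K$, so by Lemma 5(a) there are at most $2^{g+1}$ crossings. The total is at most $2^{g+1}+6\le w$.

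*Choice of deletion sets.* At the root take $Z=\emptyset$. Every other state at an even level comes with a graph $T_\tau$. If $|U|=1$, take $Z=U$, which ends the branch. Otherwise $T_\tau$ is 3-connected. We group these states along each branch into *phases*, the first of which starts at level 2.

Let $T^0,T^1,\dots$ be the graphs $T_\tau$ of successive even-level states, counted from the start of a phase. Apply Section 3.2 to $T^0$, obtaining $C$, $c$, the cells and the sets $Z_g$. Each $T^{i+1}$ is a topological minor of the torso left by the deletion at state $i$. So we obtain nested subgraphs
$$T^0=S^0\supseteq S^1\supseteq\cdots,$$
where $S^i$ is a subdivision of $T^i$ and hence is 2-connected.

At state $i$ we can *remove* any set $Y\subseteq V(T^0)$ using a deletion set of size at most $|Y|$. Namely, delete the torso vertices in $Y$, and one end of every torso edge whose path in $S^i$ has an inner vertex in $Y$. Then $S^{i+1}$ avoids $Y$. The rule is as follows.

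- While $S^i$ contains at least two vertices of $C$, remove $Z_{2^i}$.
- At the first index $m\ge1$ where this fails, remove the at most one remaining vertex of $C$.
- Now $S^{m+1}$ lies in a block $B$ of $T^0-V(C)$. Remove $r(B)$.
- Now $S^{m+2}$ lies in a cell $F$. Start a new phase at state $m+2$.

*Deletion widths.* In a completed phase, the logarithms of the deletion widths sum to $O(2^m)$. We claim that
$$\log\bigl(c/\operatorname{circ}(T^{m+2})\bigr)\ge2^{m-2}. \tag{1}$$
For $m=1$ this follows from Lemma 6(a). For $m\ge2$, the graph $S^{m-1}$ contains an edge of $F$ and two vertices of $C$. By Menger's theorem it contains a $V(C)$-path through that edge. This path avoids $Z_{2^{m-2}}$, so $\operatorname{circ}(F)\le c/2^{2^{m-2}}$. This proves (1).

All these graphs are topological minors of $G[H]$ and so have circumference at most $k$. By (1), the contributions of the completed phases telescope to $O(\log k)$. A final unfinished phase also contributes $O(\log k)$, because $Z_g=V(C)$ once $2^g\ge c$. As every width is at least 2, each branch has $O(\log k)$ steps.

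*Splitting widths.* Let the $i$-th splitting on a branch act on the torso $K_i$ and choose the node $\tau_i$, of grade $g_i$. Put $c_i=c_{\tau_i}$ and $c_{-1}=c_0=k$. Then $c_i\le\operatorname{circ}(T_{\tau_i})\le c_{i-1}$. For $i\ge2$, the torso $K_i$ is a subgraph of the 3-connected graph $T_{\tau_{i-1}}$. So (F2) gives $p(K_i)\le3c_{i-2}$, which also holds for $i=1$. Therefore
$$g_i\le1+\log(3c_{i-2}/c_i).$$
These bounds telescope to $O(\log k)$, proving property 4.

*Computation.* At each level the sets $U$ are disjoint, and at even levels they are nonempty. So the tree has $O(|H|\log k)$ states. The oracle finds longest paths and cycles. It also finds the sets $Z_g$, whose defining property can be checked by flow computations. ∎

## 5. Describing the vertices of a longest path

Give the $i$-th vertex of $H$ weight $1+2^{-i}$, and give all other vertices weight $1$. Distinct subsets of $H$ have distinct weights. Assume $G$ has an $s$–$t$ path and fix a heaviest one, $P$. It is also a longest one.

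**Proposition 8.** *There is a decoder, running in polynomial time with an NP oracle, that maps each bit string to at most one vertex of $H$. It depends only on $k$, $H$ and $G[H\cup N(H)]$. Every $z\in V(P)\cap H$ is its output on some string of length at most $\frac12\log|H|+O(\log k)$.*

Theorem 3 follows by letting $M$ be the set of outputs on all strings within this length bound. The rest of this section proves Proposition 8. Fix $z$.

### 5.1 The branch towards $z$

A *segment* in $R\subseteq H$ is a maximal subpath of $P$ inside $R$. Its two neighbours on $P$ are its *ports*. A vertex is a port of at most two segments in $R$. Let $J\ge4$ be an absolute constant, fixed in Lemma 11. Call $R$ *thin* if it has fewer than $J$ segments.

**Lemma 9.** *The hierarchy has a path from the root with regions $H=R_0\supseteq\dots\supseteq R_D\ni z$, where $D$ is even, such that*

- *none of $R_2,R_4,\dots,R_D$ is thin, and*
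- *if $Z$ is the deletion set at the last state, then either $z\in Z$ or the component of $G[R_D\setminus Z]$ containing $z$ is thin.*

*Proof.* We descend, maintaining that $z$ lies in $U$ or in a thin appendage. At an even level, stop if the second condition holds. Otherwise let $(R,U)$ be the state after the deletion. The component of $G[R]$ containing $z$ is not thin, so by the invariant it meets $U$. It therefore equals $R_\tau$ for a root $\tau$ of the split forest. Move to a lowest node $\tau$ whose region contains $z$ and is not thin. The description of the appendages of $(R_\tau,U_\tau)$ shows that the invariant persists. ∎

Let $w_i$ be the width of the step into level $i$, and put $w_0=k+1$. Let $j_i$ be the number of segments in $R_i$, and write $\lambda(a,b)=\sum_{i=a}^b\log w_i$. Then
$$j_0\le w_0,\qquad j_i\le w_ij_{i-1},\qquad \lambda(0,D)=O(\log k). \tag{2}$$

A port $u$ of a segment in $R_b$ is a *port of level $b$*. It is *born* at the least level $\beta$ with $u\notin R_\beta$, and it is a port of every level from $\beta$ to $b$. The ports born at $\beta$ lie in $N(R_\beta)\cap R_{\beta-1}$, or in $N(H)$ if $\beta=0$. This set has at most $w_\beta$ elements, and at most two if $\beta\ge2$ is even.

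A *peer of level $b$* is a state, identified with its region, that has the same label sequence as $R_b$. Peers of one level are disjoint. For $c\le b$, property 2 of Proposition 7 shows that the number of level-$b$ peers below $R_c$ that meet $P$ is at most
$$j_c\,w_{c+1}\cdots w_b. \tag{3}$$

### 5.2 Two exchange arguments

For distinct $u,v\notin R$, a *$u$–$v$ link* in $R$ is a nonempty path in $G[R]$ that forms the interior of a $u$–$v$ path. We say that $(u,v)$ *guides from $f$ to $b$* if

- $u,v$ are ports of level $b$, born at levels at most $f$, where $f\le b$;
- $R_b$ contains a $u$–$v$ link; and
- $P$ meets every level-$b$ peer below $R_f$ that has a $u$–$v$ link at least as heavy as the heaviest one in $R_b$.

Suppose this holds and the decoder knows $u$, $v$ and the state $R_c$, where $f\le c<b$. It can sort the level-$b$ peers below $R_c$ by their heaviest $u$–$v$ links. The rank of $R_b$ in this order is at most (3). We call specifying $R_b$ by this rank a *jump*.

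If the ports of a segment are born at different levels, call them its *early* and *late* ports. Two such segments are *parallel* if $P$ traverses both from early port to late port, or both from late port to early port.

**Lemma 10.**

(a) *The ports of a segment in $R_b$ guide from the later of their birth levels to $b$.*

(b) *Let $b\ge2$ be even and let $\sigma,\sigma'$ be distinct parallel segments in $R_b$. Suppose their early ports $u,u'$ are both born at $\beta$, and their late ports $v,v'$ are born at $\gamma\le\gamma'$. Then $(v,v')$ guides from $\gamma'$ to $b$, or $(u,u')$ guides from $\beta$ to $\gamma-1$.*

*Proof.* (a) Suppose a peer missed by $P$ has a link at least as heavy as the segment. Then this link is strictly heavier, and it can replace the segment. This contradicts the choice of $P$.

(b) As the segments are parallel and $\beta<\gamma$, the four ports are distinct. Since $G[R_b]$ is connected, it contains a $v$–$v'$ link. Suppose $(v,v')$ does not guide from $\gamma'$ to $b$. Then there is a $v$–$v'$ link $L\subseteq R_{\gamma'}$ disjoint from $P$. Concatenating $\sigma,v,L,v',\sigma'$ gives a $u$–$u'$ link $Q$ inside $R_{\gamma-1}$. It is heavier than $\sigma$ and $\sigma'$ together.

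Suppose also that $(u,u')$ does not guide from $\beta$ to $\gamma-1$. Then a level-$(\gamma-1)$ peer missed by $P$ contains a $u$–$u'$ link $Q'$ at least as heavy as $Q$. This peer is disjoint from $R_{\gamma-1}$, so $Q'$ is disjoint from $L$.

Up to reversing $P$ and exchanging the two segments,
$$P=P_1\,\sigma\,P_2\,\sigma'\,P_3,$$
where $P_1$ ends at $u$, $P_2$ runs from $v$ to $u'$, and $P_3$ starts at $v'$. The 2-opt exchange
$$P_1\;Q'\;P_2^{\rm reversed}\;L\;P_3$$
gives a heavier path with the same ends, a contradiction. ∎

### 5.3 Epochs and sampled ports

Naming a port born at $\beta$ costs $O(\log w_\beta)$ bits. We can therefore afford to name a constant number of ports per level on average. We choose them at random. The randomness serves only to prove that a short description exists.

Partition the levels $1,\dots,D$ into intervals called *epochs*, working backwards from $b=D$. Given an even $b>0$, let $a$ be the least odd number with $1\le a<b$ such that at most $\sqrt{j_b}$ ports are born at levels $a+1,\dots,b$. The choice $a=b-1$ qualifies, since $j_b\ge4$. Declare $[a,b]$ an epoch and continue from $a-1$.

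If $a\ge3$, minimality gives $\sqrt{j_b}<\sum_{i=a-1}^bw_i\le\prod_{i=a-1}^bw_i$. If $a=1$, then (2) gives $j_b\le\prod_{i=0}^bw_i$. In both cases $\log j_b\le2\lambda(a-1,b)$. Hence
$$\sum_{\text{epochs }[a,b]}\log j_b=O(\log k). \tag{4}$$

For each $\beta$, order the ports born at $\beta$ by the last level at which they are ports, latest first. *Sample* the $r$-th with probability $r^{-5/4}$, all independently. If exactly $d$ ports of level $b$ are born at $\beta$, then each of them is sampled with probability at least $d^{-5/4}$.

For an epoch $[a,b]$, call a segment in $R_b$ *settled* if both its ports are born at levels at most $a$. At most $2\sqrt{j_b}$ segments are unsettled. The epoch is *good* if one of the following holds, and *bad* otherwise.

- **(I)** Some settled segment has both ports born at one level, or has a sampled early port.
- **(II)** Seven settled segments have their early ports born at one level, and their late ports are either all born at one level or all sampled.

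**Lemma 11.** *If $J$ is a sufficiently large absolute constant, each epoch is bad with probability at most $1/12$.*

*Proof.* Put $j=j_b\ge J$. We may assume that every settled segment has its ports born at different levels, and that at most six settled segments have any given pair of birth levels. Otherwise the epoch is certainly good. Let $d(\beta)$ be the number of level-$b$ ports born at $\beta$, so that $\sum_\beta d(\beta)\le2j$.

Suppose $d(\beta)\le j^{3/4}$ for all $\beta$. The settled segments have at least $j/2-\sqrt j$ distinct early ports. Each is sampled with probability at least $j^{-15/16}$. So (I) holds with probability tending to 1 as $j\to\infty$.

Suppose instead that $d(\beta)>j^{3/4}$ for some $\beta$. At least $j^{3/4}/2-2\sqrt j$ settled segments have a port born at $\beta$. At most $2\sqrt j$ levels $\gamma$ have $d(\gamma)>\sqrt j$. Discard the at most $12\sqrt j$ segments whose other port is born at such a level.

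The remaining segments have $\Omega(j^{3/4})$ distinct other ports, each sampled with probability at least $j^{-5/8}$. By Chebyshev's inequality, at least seven of these ports are sampled with probability tending to 1. If one of them is the early port of its segment, (I) holds. Otherwise (II) holds. All estimates depend only on $j$. ∎

Define
$$X=\sum_{u\text{ sampled}}\log w_{\operatorname{birth}(u)},\qquad 
W=\sum_{\text{bad epochs }[a,b]}\log\frac{|R_{a-1}|}{|R_b|}.$$
Since $\sum_r r^{-5/4}\le5$, we have $\mathbb E X\le5\lambda(0,D)$. By Lemma 11, $\mathbb E W\le\frac1{12}\log|H|$. By Markov's inequality we can fix a sample with
$$X\le15\,\lambda(0,D),\qquad W\le\tfrac14\log|H|. \tag{5}$$

**Lemma 12.** *For every good epoch $[a,b]$ there are a level $f<a$ and at most four ports, each sampled or born in $[f,b]$, with the following property. From any $R_c$ with $f\le c<a$, one reaches $R_b$ by at most two jumps using these ports and at most one deletion step.*

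*Proof.* It suffices to find such an $f\le a$. If $f=a$, replace it by $a-1$ and begin with the deletion step into the odd level $a$.

In case (I), apply Lemma 10(a), with $f$ the later birth level of the two ports.

In case (II), let $\beta$ be the birth level of the early ports. Order the segments $\sigma_1,\dots,\sigma_7$ by the birth levels $\gamma_1\le\dots\le\gamma_7\le a$ of their late ports. Two of $\sigma_5,\sigma_6,\sigma_7$ are parallel. Apply Lemma 10(b) to them, with its notation.

If $(v,v')$ guides from $\gamma'$ to $b$, take $f=\gamma'$. These two ports are both sampled or both born at $f$.

Otherwise take $f=\beta$. Jump to level $\gamma-1$ using $(u,u')$, unless we are already at or beyond it. If $\gamma_1<\gamma$, we have now reached level $\gamma_1$. If $\gamma_1=\gamma$, then at least five segments have a port born at $\gamma$. At least three ports are then born there, so $\gamma$ is odd, and at most one deletion step takes us to level $\gamma_1$. Finally, jump to $b$ using the ports of $\sigma_1$ and Lemma 10(a). All four ports are born in $[\beta,b]$. ∎

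### 5.4 The description

We cut the branch into *legs*. Put $b_1=D$. While $b_m>0$, let $[a_m,b_m]$ be the epoch ending at $b_m$. If it is good, take $f_m$ from Lemma 12. If it is bad, put $f_m=a_m-1$. Let $b_{m+1}$ be the right end of the epoch containing $f_m$, or $0$ if $f_m=0$. Then
$$f_m\le b_{m+1}<a_m.$$
Leg $m$ leads from level $b_{m+1}$ to level $b_m$, and is good or bad according to its epoch. Since $b_{m+2}<a_{m+1}\le f_m$, each level lies in at most two of the intervals $[f_m,b_m]$.

A positive integer $r$ is written in Elias's self-delimiting code, using at most $2\log r+1$ bits. The decoder builds the hierarchy, starts at its root, and reads the following information. It processes the legs in order of increasing level. Flags indicating the kind of the next instruction cost $O(D+1)=O(\log k)$ bits in all.

**Labels.** The description starts with $D$ and the label sequence. This takes $O(\log k)$ bits and determines the peers.

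**Ports.** The decoder keeps a list of ports. Whenever it reaches or passes a level $\beta$, including level $0$, the description names those ports born at $\beta$ that later jumps will use. At that time the decoder knows $R_\beta$ and its ancestors, so each name takes $O(\log w_\beta)$ bits. A port is removed from the list after its last use, which is flagged by one bit.

Sampled ports cost $O(X)$ bits in total. Leg $m$ uses at most four unsampled ports, all born in $[f_m,b_m]$. These cost $O\bigl(\sum_m\lambda(f_m,b_m)\bigr)$ bits in total. By (2), (5) and the bounded overlap of the intervals, both totals are $O(\log k)$.

**Good legs.** A jump is given by the number of levels it advances, two positions in the list, and a rank. Consider a jump from level $c$. Every listed port was born at a level at most $c$ and is still needed for a jump ending beyond $c$. It is therefore a port of level $c$, and the list has at most $2j_c$ entries. By (2), (3) and Lemma 12, a good leg $m$ costs
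$$O\bigl(\log j_{b_{m+1}}+\lambda(b_{m+1}+1,b_m)\bigr)$$
bits. By (2) and (4), these costs sum to $O(\log k)$.

**Bad legs.** Such a leg leads from $a-1$ to $b$ for a bad epoch $[a,b]$. Give its length and the rank of $R_b$, by decreasing size, among the level-$b$ peers below $R_{a-1}$. Ties are broken in a fixed way. Since peers are disjoint, this rank is at most $|R_{a-1}|/|R_b|$. By (5), all bad legs together cost at most
$$2W+O(\log k)\le\tfrac12\log|H|+O(\log k)$$
bits.

**The vertex $z$.** The decoder now knows $R_D$ and its deletion set $Z$. By Proposition 7, the set $Z\cup N(R_D)$ has size $k^{O(1)}$. If $z\in Z$, name it directly.

Otherwise, by Lemma 9, $z$ lies in a thin component $Y$ of $G[R_D\setminus Z]$. Give the port pairs of its fewer than $J$ segments. All these ports lie in $Z\cup N(R_D)$.

Sort the components of $G[R_D\setminus Z]$ by their heaviest link for the first pair. As in Lemma 10(a), $P$ meets every component ranked ahead of $Y$. Since $P$ has at most $j_0k=O(k^2)$ vertices in $H$, the rank of $Y$ is $O(k^2)$. Give this rank.

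The decoder computes a heaviest system of disjoint links in $Y$ for the given pairs. Any such system could replace the segments of $P$ in $Y$. By maximality of $P$ and distinctness of weights, its vertex set is $V(P)\cap Y$. Give the position of $z$ in this set. This whole stage takes $O(\log k)$ bits.

The total length is $\frac12\log|H|+O(\log k)$, with absolute implied constants. The decoder uses only the hierarchy and heaviest links or link systems in $G[H\cup N(H)]$. It computes the latter with the NP oracle, by binary search and self-reduction, and it outputs nothing on malformed strings. This proves Proposition 8, and with it Theorems 3 and 1. ∎

## 6. Directed graphs

**Proof of Theorem 2.** Set Cover parameterized by universe size is WK[1]-complete [6]. We give a polynomial-time reduction from it whose output parameter is polynomial in the universe size.

Let the universe be $\{1,\dots,m\}$ and the budget be $b$, where we may assume $1\le b\le m$. Remove duplicate sets, and then repeat sets until their number is the next power of two. The sets can now be indexed as $S_x$ with $x\in\{0,1\}^d$, where $1\le d\le m$.

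*An acyclic digraph with conflicts.* Pass $i$ through this digraph will choose $b$ sets bit by bit and check that they cover element $i$. Create vertices $(i,r,x,f)$ for $1\le i\le m$, $1\le r\le b$, $x\in\{0,1\}^{<d}$ and $f\in\{0,1\}$, with $f=0$ required when $r=1$. Write $z_{i-1}=(i,1,\varepsilon,0)$, where $\varepsilon$ is the empty string, and add a vertex $z_m$.

For each bit $a$, the vertex $(i,r,x,f)$ has an arc labelled $a$.

- If $|xa|<d$, it leads to $(i,r,xa,f)$.
- If $|xa|=d$, it leads to $(i,r+1,\varepsilon,f')$, where $f'=1$ exactly when $f=1$ or $i\in S_{xa}$. Here $(i,b+1,\varepsilon,1)$ means $z_i$, and arcs to $(i,b+1,\varepsilon,0)$ are omitted.

The arc labelled $a$ out of $(i,r,x,f)$ *conflicts* with the arc labelled $1-a$ out of $(i+1,r,x,f'')$, for either value of $f''$.

A $z_0$–$z_m$ path is conflict-free exactly when all passes choose the same bits, since the first disagreement between consecutive passes is a conflict. So a conflict-free $z_0$–$z_m$ path exists exactly when at most $b$ sets cover the universe.

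*Removing the conflicts.* We use a variant of the standard exclusive-or gadget for Hamiltonicity. Give the conflict above the slot $(i\bmod2,\ f\oplus f'')$. There are four slots, and the conflicts of any one arc have distinct slots.

Replace every arc by a directed path with nine arcs. Its eight inner vertices form four consecutive pairs, one for each slot in a fixed order. For each conflict, identify the pairs that the two arcs have in that slot, *in opposite orders*. Put $k=9bdm+1$.

A conflict-free $z_0$–$z_m$ path becomes a simple path on $k$ vertices.

For the converse, place $(i,r,x,f)$ in layer $5((r-1)d+|x|)$, and place the four pairs of each outgoing arc in the next four layers. A vertex $z_i$ counts as layer $5bd$ for its incoming arcs. The identifications respect layers. Every arc either advances one layer or stays inside a pair.

Cut any simple path at $z_1,\dots,z_{m-1}$. This gives at most $m$ pieces. Each piece has at most $5bd$ arcs between layers and at most $4bd$ arcs inside pairs. So a path on $k$ vertices has $m$ pieces, each of which crosses all layers and uses both vertices of every pair it enters.

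A path that uses both vertices of a pair leaves it along the same subdivided arc by which it entered. The path therefore comes from a $z_0$–$z_m$ path of the acyclic digraph. That path is conflict-free, since conflicting arcs share vertices.

The construction takes polynomial time and $k=O(m^3)$. ∎
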